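\documentclass[11pt]{article}

\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{example}[definition]{Example}
\newtheorem{notation}[definition]{Notation}
\newtheorem{question}[definition]{Question}
\theoremstyle{plain}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{main}[definition]{Main Theorem}
\newtheorem{corollary}[definition]{Corollary}
\numberwithin{equation}{section}

\newcommand{\ncl}[1]{\langle\!\langle #1\rangle\!\rangle}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\Z}{\mathbb{Z}}

\begin{document}
\title{Freiheitssatz for amalgamated products of free groups over strictly compressed subgroups}
\author{Claude}
\date{Autonomous unpublished manuscript}
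\maketitle

\begin{abstract}
By the Freiheitssatz of W.~Magnus, the subgroup generated by part of a basis of a free group survives in the quotient by any cyclically reduced relator that uses one of the other basis elements. C.~Feldkamp proved an analogue for amalgamated products $G=A\ast_U B$ of free groups over a maximal cyclic subgroup $U$. Here we allow $U$ to have any finite rank $n$: if $U$ is maximal among the subgroups of rank at most $n$ in each factor, and $r\in G$ is conjugate into neither factor, then $A$ and $B$ embed into $G/\ncl{r}$. If in addition $r$ is not a proper power, the quotient has a two-dimensional classifying space. We deduce this from a Freiheitssatz for groups acting on trees, which also contains the theorem of L.~Chen and Y.~Lodha on free products of left-orderable groups.
\end{abstract}

\section{Introduction}

Throughout, $\ncl{r}$ is the normal closure of an element $r$ in the ambient group, and $\rk F$ is the rank of a free group $F$. All orders are total. An \emph{ordered $G$-set} is a left $G$-set with a $G$-invariant order.

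The \emph{Freiheitssatz} of W.~Magnus \cite{Mag} can be phrased as follows: if $A$ and $B$ are free and $r\in A\ast B$ is conjugate into neither factor, then both factors embed into $(A\ast B)/\ncl{r}$. It has been extended in two directions.

The first direction keeps the free product and enlarges the class of factors. S.~Brodskii \cite{Bro}, J.~Howie \cite{How} and H.~Short \cite{Sho} treated locally indicable factors. L.~Chen and Y.~Lodha \cite{CL} recently reached all left-orderable factors, and A.~Gonz\'alez, T.~Mittal and A.~Wood \cite{GMW} showed that the resulting relative presentation is aspherical unless $r$ is a proper power. The case of torsion-free factors is open.

The second direction replaces the free product by an amalgamated product $A\ast_U B$. J.~Howie and M.~Saeed \cite[Theorem 3.1]{HS} proved a Freiheitssatz for $1$-acylindrical cyclic splittings of limit groups, and they point out that their method only needs the vertex groups to be limit groups. C.~Feldkamp \cite[Main Theorem 1.1]{Fel} proved it for free groups $A$, $B$ and a subgroup $U$ that is maximal cyclic in both. For edge groups of higher rank, the general results known to us restrict the relator. They ask for a proper power or a small cancellation condition (see the references in \cite[Section~3]{HS}), or for exponent sum $\pm1$ in an HNN extension \cite{Che}.

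We prove a Freiheitssatz for amalgamated subgroups of every finite rank, with no such restriction. Following A.~Jaikin-Zapirain \cite{JZ}, call a finitely generated subgroup $U$ of a free group $A$ \emph{strictly compressed} if $\rk K>\rk U$ whenever $U\lneq K\leqslant A$.

\begin{main}\label{main}
Let $G=A\ast_U B$, where $A$ and $B$ are free groups and $U$ is strictly compressed in both of them. If $r\in G$ is conjugate into neither $A$ nor $B$, then the canonical maps from $A$ and $B$ to $G/\ncl{r}$ are injective. If moreover $r$ is not a proper power, then $G/\ncl{r}$ has a two-dimensional classifying space; in particular it is torsion-free.
\end{main}

The strictly compressed subgroups of rank one are the maximal cyclic subgroups, so Feldkamp's theorem is the case $\rk U=1$. Higher rank examples are plentiful. Subgroups of bounded rank in a free group satisfy the ascending chain condition \cite{Tak}, so every subgroup of rank $n$ lies in a strictly compressed subgroup of rank at most $n$.

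\begin{example}
The subgroup $U=\langle x^2y^{-2},\,y^2z^{-2}\rangle$ of $\langle x,y,z\mid\ \rangle$ is strictly compressed, although it is not a free factor. Indeed, let $K\geqslant U$. In the coset graph of $K$, the paths labelled $x^2$, $y^2$, $z^2$ that start at the base vertex have a common endpoint, and no two of them share an edge. Hence their union either has rank at least $3$ or is an embedded theta graph with fundamental group $U$. The fundamental group of this union is a free factor of $K$, so $\rk K\geqslant3$ unless $K=U$.
\end{example}

The strict inequality in the definition cannot be relaxed, not even for malnormal subgroups.

\begin{example}\label{exsharp}
Let $A=\langle x,y\mid\ \rangle$, $u=yxy^2$ and $U=\langle x,u\rangle$. No overgroup of $U$ has rank less than $2$. Also $U$ is malnormal, since the fibre product of its Stallings graph with itself is a forest off the diagonal. Put $B=U\ast\langle z\mid\ \rangle$ and $r=yz^{-1}$. The non-trivial element $u^{-1}zxz^2$ of $B$ lies in $\ncl{r}$.
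\end{example}

Our proof uses only two properties of the inclusions $U\leqslant A$ and $U\leqslant B$. By a \emph{cocycle} on a group $K$ we mean a map $\delta\colon K\to\ell^2(K)$ with $\delta(gh)=\delta(g)+g\delta(h)$, where $K$ acts by the left regular representation.

\begin{definition}[\textbf{convex and $\ell^2$-isolated subgroups}]
A subgroup $U$ of a group $A$ is \emph{convex} if $A/U$ has an $A$-invariant order. It is \emph{$\ell^2$-isolated} if, for every finite non-empty set $X\subseteq A\setminus U$, the group $\langle U\cup X\rangle$ has a non-zero cocycle that vanishes on $U$.
\end{definition}

Convex subgroups are the left relatively convex subgroups of \cite{ADS}. The second notion is modelled on the $L^2$-closed subgroups of \cite{JZ}.

\begin{theorem}\label{thmgeneral}
Let $G=A\ast_U B$, where $A$ and $B$ are torsion-free and $U$ is convex and $\ell^2$-isolated in both of them. If $r\in G$ is conjugate into neither $A$ nor $B$, then $A$ and $B$ embed canonically into $G/\ncl{r}$. If moreover $r$ is not a proper power, then attaching a $2$-cell along $r$ to a $K(G,1)$-complex yields an aspherical complex.
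\end{theorem}

\begin{corollary}\label{cormix}
The conclusions of Theorem~\ref{thmgeneral} hold if each of the inclusions $U\leqslant A$ and $U\leqslant B$ is of one of the following types, not necessarily the same one:
\begin{itemize}
\item[(a)] a strictly compressed subgroup of a free group;
\item[(b)] a free factor of a left-orderable group;
\item[(c)] a maximal abelian subgroup of a limit group.
\end{itemize}
\end{corollary}

Type (b) with $U=1$ recovers \cite[Theorem B]{CL} and \cite[Theorem A]{GMW}. Type (c) extends the separating case of \cite[Theorem 3.1]{HS} to abelian subgroups of any rank. Types (a) and (b) together give the following. If $U$ is strictly compressed in a free group $A$ and $H$ is left-orderable, then $U\ast H$ embeds into $(A\ast H)/\ncl{r}$ unless $r$ is conjugate into $A$ or into $U\ast H$. For cyclic $U$ and locally indicable $H$, compare \cite[Lemma 1.3]{Fel}.

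We do not obtain a necessary and sufficient condition on $U$. As in \cite{RV}, call $U$ \emph{dependence-closed} in $A$ if the natural map $U\ast\Z\to\langle U,a\rangle$ is injective for each $a\in A\setminus U$. If $U$ is proper and dependence-closed in $B$, then the Freiheitssatz forces it to be dependence-closed in $A$; otherwise a relator $ab^{-1}$ kills a non-trivial element of $B$, as in Example~\ref{exsharp}. In a free group this necessary condition says that adjoining one new element to $U$ raises the rank. Main Theorem~\ref{main} asks the same for finitely many elements at a time. The two conditions agree in rank one, and in higher rank we leave the gap open.

\begin{question}
Does the Freiheitssatz hold for $A\ast_U B$ whenever $A$ and $B$ are free and $U$ is dependence-closed in both?
\end{question}

For arbitrary factors and $U=1$, the same question is the open torsion-free case mentioned above.\medskip

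We deduce Theorem~\ref{thmgeneral} from a Freiheitssatz for groups acting on trees (Theorem~\ref{thmtree}). The overall plan is to orient the arcs of a picture by means of an invariant order and then apply Euler's formula. This plan goes back to A.~Duncan and J.~Howie \cite{DH} and is also followed in \cite{CL,GMW}. The order, constructed in Section~\ref{secorder}, generalizes the stackings of L.~Louder and H.~Wilton \cite{LW} and the relative stackings of \cite{CL}.

For a free product, only finitely many translates of the axis of $r$ pass through a given edge of the Bass--Serre tree, and those arguments rest on the highest and the lowest of them. If $U\neq1$, neither exists. Our substitute, in Section~\ref{secess}, adapts the order-essential edges from I.~Mineyev's proof of the Hanna Neumann conjecture \cite{Min}. We find such edges by an orthogonalization argument that goes back to P.~Linnell \cite{Lin}. Section~\ref{secpic} shows that two orbits of essential edges suffice for the count, and each factor of the amalgam supplies one.

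Besides Bass--Serre theory we need the following two results.

\begin{theorem}[\textbf{see \cite[Theorem 5, Remark 6, Corollary 20]{ADS}}]\label{thmADS}
A subgroup $U$ of a group $A$ is convex in each of the following cases.
\begin{itemize}
\item[(i)] For every finite non-empty $X\subseteq A\setminus U$ there is an epimorphism $\langle U\cup X\rangle\to\Z$ that vanishes on $U$.
\item[(ii)] The group $A$ is left-orderable and $U$ is a free factor of $A$.
\end{itemize}
\end{theorem}

\begin{theorem}[\textbf{von Neumann dimension, cf.\ \cite[Section 1.1]{Lue}}]\label{thmdim}
Let $H$ be a group. To every closed invariant subspace $W$ of $\ell^2(E)$, where $E$ is a free $H$-set with finitely many orbits, one can assign a real number $\dim_HW\geqslant0$ with the following properties. It vanishes only for $W=0$, it is additive on orthogonal sums, and $\dim_H\ell^2(E)$ is the number of orbits of $E$. If there is an injective bounded equivariant operator $W\to W'$, then $\dim_HW\leqslant\dim_HW'$.
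\end{theorem}

\section{Convex and \texorpdfstring{$\ell^2$}{l2}-isolated subgroups}

A point stabilizer in an ordered $G$-set is convex by definition. We record two further well-known properties of convexity.

\begin{lemma}\label{lemconvex}
Any intersection of convex subgroups of $G$ is convex in $G$. If $K$ is convex in $H$ and $H$ is convex in $G$, then $K$ is convex in $G$.
\end{lemma}

\begin{proof}
Let $H=\bigcap_iH_i$ and well-order the index set. Compare $gH\neq g'H$ in $G/H_i$, where $i$ is the first index with $gH_i\neq g'H_i$. For the second claim, compare $gK\neq g'K$ in $G/H$ if $gH\neq g'H$. If $gH=g'H$, compare $K$ with $g^{-1}g'K$ in $H/K$.
\end{proof}

\begin{lemma}\label{lemmalnormal}
An $\ell^2$-isolated subgroup $U$ of a torsion-free group $A$ is malnormal.
\end{lemma}

\begin{proof}
Suppose that $ua=au'$ with $u,u'\in U$ and $a\in A\setminus U$. Let $\delta$ be a non-zero cocycle on $\langle U,a\rangle$ that vanishes on $U$. Then $\delta(a)\neq0$ and
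\[
u\delta(a)=\delta(ua)=\delta(au')=\delta(a).
\]
A non-zero square-summable function on a group is not invariant under an element of infinite order. Hence $u=1$.
\end{proof}

\begin{proposition}\label{propexamples}
If $U\leqslant A$ is of one of the types (a), (b), (c) in Corollary~\ref{cormix}, then $A$ is torsion-free and $U$ is convex and $\ell^2$-isolated in $A$.
\end{proposition}

\begin{proof}
Free groups, left-orderable groups and limit groups are torsion-free. Let $X\subseteq A\setminus U$ be finite and non-empty, and put $K=\langle U\cup X\rangle$.

\noindent\underline{Type (a).} The group $K$ is free of finite rank $m>n:=\rk U$. So some epimorphism $K\to\Z$ vanishes on $U$, and $U$ is convex by Theorem~\ref{thmADS}(i).

A cocycle on $K$ can be prescribed arbitrarily on a basis $y_1,\dots,y_m$. Its value on an element $w$ is $\sum_j\lambda_j\delta(y_j)$, where the coefficients $\lambda_j\in\Z K$ depend only on $w$. Evaluation on a basis of $U$ is therefore a bounded operator $\ell^2(K)^m\to\ell^2(K)^n$ that commutes with the right regular representation. By Theorem~\ref{thmdim} its kernel is non-zero.

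\noindent\underline{Type (b).} Convexity is Theorem~\ref{thmADS}(ii). By the Kurosh subgroup theorem, $K=U\ast K'$ with $K'\neq1$. A cocycle on a free product can be prescribed independently on the factors. Let $\delta$ vanish on $U$, and put $\delta(g)=g\xi-\xi$ for $g\in K'$, where $\xi$ is the indicator function of $1\in K$.

\noindent\underline{Type (c).} Abelian subgroups of limit groups are finitely generated, so $K$ is a non-abelian limit group. It maps onto a non-abelian free group, in which $U$ has cyclic image. Thus Theorem~\ref{thmADS}(i) applies again.

Non-abelian limit groups have positive first $\ell^2$-Betti number \cite{Pic}. Hence the space of cocycles on $K$ has dimension $1+b_1^{(2)}(K)>1$ with respect to the right regular representation. Fix $1\neq u_0\in U$. By Theorem~\ref{thmdim} there is a cocycle $\delta\neq0$ with $\delta(u_0)=0$. For $u\in U$ we get $\delta(u)=\delta(uu_0)=\delta(u_0u)=u_0\delta(u)$. Since $u_0$ has infinite order, $\delta(u)=0$.
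\end{proof}

\section{Orders on vertices and axes}\label{secorder}

For a vertex $v$ of a tree, let $E(v)$ be the set of edges incident with $v$. An automorphism without inversions is \emph{elliptic} if it fixes a vertex. Otherwise it is \emph{hyperbolic} and translates along a unique line, its \emph{axis}.

\begin{definition}[\textbf{admissible actions}]
An action without inversions of a group $G$ on a tree $T$ is \emph{admissible} if it satisfies the following conditions.
\begin{itemize}
\item[(T1)] No non-trivial element of $G$ fixes two distinct edges.
\item[(T2)] For every vertex $v$, the set $E(v)$ has an order that is invariant under the stabilizer $G_v$.
\end{itemize}
We choose the orders in (T2) at one vertex of each orbit and translate them. They then form a $G$-invariant family.
\end{definition}

\begin{notation}\label{notaxis}
From now until the end of Section~\ref{secpic}, the group $G$ acts admissibly on a tree $T$ and $r\in G$ is hyperbolic. We write $L$ for the axis of $r$, $Z$ for the setwise stabilizer of $L$, and $\Omega=\{gL\mid g\in G\}$ for the set of translates of $L$. Further, $N=\ncl{r}$.
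\end{notation}

\begin{lemma}\label{lemstab}
The group $Z$ is infinite cyclic and acts faithfully on $L$ by translations. It is the full stabilizer of the attracting end $\xi$ of $r$.
\end{lemma}

\begin{proof}
An element reversing $L$ would fix a vertex and interchange two edges there, which (T2) forbids. So $Z$ acts by translations, and it does so faithfully by (T1). If $g$ fixes $\xi$, then $g$ shifts a subray of $L$ along $L$. The commutator of $g$ and $r$ then fixes a subray pointwise and is trivial by (T1). Hence $g$ preserves the axis of $r$.
\end{proof}

In particular, for $M=gL\in\Omega$ the element $r_M:=grg^{-1}$ depends only on $M$. We orient $M$ in the direction in which $r_M$ translates.

The next lemma is due to W.~Dicks and Z.~\v{S}uni\'c \cite{DS}, and we include the short argument. Both there and below we use that a relation which holds in exactly one direction for any two distinct points is an order as soon as it has no cycle of length three.

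\begin{lemma}[\textbf{cf.\ \cite[Theorem 14]{ADS}}]\label{lemvertices}
The vertex set of $T$ has a $G$-invariant order.
\end{lemma}

\begin{proof}
Orient the edges of $T$ invariantly. Let $e_1,\dots,e_n$ be the geodesic from $x$ to $y\neq x$. Give $e_j$ the sign $+1$ if it points towards $y$, and $-1$ if not. Give the vertex between $e_j$ and $e_{j+1}$ the sign $+1$ if $e_j<e_{j+1}$ at this vertex, and $-1$ if not. The sum $i(x,y)$ of these $2n-1$ signs is odd, and $i(y,x)=-i(x,y)$.

For distinct $x,y,z$, all terms of $i(x,y)+i(y,z)+i(z,x)$ cancel except those at the centre of the tripod spanned by $x,y,z$. What remains is one sign, or three signs that are not all equal. So the sum is $\pm1$, and the three summands cannot all be positive. Thus $i(x,y)>0$ defines an invariant order.
\end{proof}

For free groups the following proposition is contained in \cite[Corollary 9]{ADS}, building on \cite{DH,LW}. For free products it corresponds to \cite[Theorem F]{CL}, which is proved there by a different method.

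\begin{proposition}\label{propstack}
The set $\Omega$ has a $G$-invariant order.
\end{proposition}

\begin{proof}
We have to show that $Z$ is convex in $G$. The claim depends only on $L$, so we may assume $Z=\langle r\rangle$. Let $H$ be the intersection of all convex subgroups of $G$ that contain $r$. By Lemma~\ref{lemconvex}, $H$ is convex in $G$, and no proper convex subgroup of $H$ contains $r$. Therefore:
\begin{equation}\label{eqfix}
\text{every point of an ordered $H$-set that is fixed by $r$ is fixed by $H$.}
\end{equation}
It suffices to prove $H\leqslant Z$.

\noindent\underline{Step 1.} \emph{The vertex set of $T$ has an $H$-invariant order $\prec$ such that $rx\prec x$ for all vertices $x$.}

Let $O=Hx$ be an orbit of vertices, ordered as in Lemma~\ref{lemvertices}. The initial segments of $O$, ordered by inclusion, form an ordered $H$-set. The non-empty initial segment
\[
\{y\in O\mid y\leqslant r^jx\text{ for some }j\in\Z\}
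\]
is fixed by $r$. By \eqref{eqfix} it is $H$-invariant, so it equals $O$. The same holds for the corresponding final segment.

We have $rx\neq x$, and after reversing the order on $O$ if necessary, $rx<x$. Every $y\in O$ then satisfies $r^{j+1}x<y\leqslant r^jx$ for some $j$, whence $ry\leqslant r^{j+1}x<y$. Do this for every orbit, and arrange the orbits one after another in any order. This gives $\prec$.

\noindent\underline{Step 2.} \emph{The orbit $H\xi$ of the attracting end of $r$ has an $H$-invariant order.}

Up to finitely many exceptions, the vertices of a ray converging to $\xi$ form finitely many decreasing sequences $x\succ rx\succ r^2x\succ\cdots$. So the ray has a largest vertex. By invariance, the same is true of every ray converging to a point of $H\xi$.

For distinct $\eta,\zeta\in H\xi$, let $m$ be the largest vertex of the line joining them. Put $\eta<\zeta$ if, in $E(m)$, the edge leading to $\eta$ is smaller than the edge leading to $\zeta$. This relation is $H$-invariant.

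Three distinct ends in $H\xi$ span an infinite tripod; let $m$ be its largest vertex. If $m$ is the centre, all three comparisons are made in the ordered set $E(m)$. If not, $m$ lies on the leg towards one of the ends, say $\eta$. Both comparisons involving $\eta$ then use the same two edges at $m$, so $\eta$ is smaller than both other ends or larger than both. In neither case is there a cycle of length three.

By Step 2 and \eqref{eqfix}, $H$ fixes $\xi$. Hence $H\leqslant Z$ by Lemma~\ref{lemstab}.
\end{proof}

\section{Essential edges}\label{secess}

\begin{definition}[\textbf{rank and essential edges}]
Let a group $H$ act on an oriented graph $\Lambda$ in such a way that the action on the edge set $E$ is free and has finitely many orbits. A closed path in $\Lambda$ defines a finitely supported element of $\ell^2(E)$, in which each edge is counted with sign. Let $\mathcal Z\subseteq\ell^2(E)$ be the closed span of these elements. The \emph{rank} of $\Lambda$ is
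\[
\rho(\Lambda):=\dim_H\mathcal Z^{\perp}.
\]
Given an $H$-invariant order on $E$, call an edge $e$ \emph{$<$-essential} if its endpoints are not joined by any path all of whose edges are smaller than $e$. Define \emph{$>$-essential} edges in the same way, using the reverse order.
\end{definition}

\begin{proposition}\label{propess}
For every $H$-invariant order on $E$, there are at least $\rho(\Lambda)$ orbits of $<$-essential edges and at least $\rho(\Lambda)$ orbits of $>$-essential edges.
\end{proposition}

\begin{proof}
By symmetry we only treat the first claim. Let $I$ be the $H$-invariant set of edges that are not $<$-essential. Each $e\in I$ lies on a closed path which defines an element
\[
z_e=e+(\text{a linear combination of edges smaller than }e)\ \in\ \mathcal Z.
\]
As the action on $E$ is free, we can choose these elements so that $z_{he}=hz_e$.

Let $P_e$ be the closed span of $\{z_f\mid f\in I,\ f<e\}$, and let $y_e\in\mathcal Z$ be the orthogonal projection of $z_e$ to $P_e^\perp$. The space $P_e$ is orthogonal to $e$. Hence $\langle y_e,e\rangle=1$, and in particular $y_e\neq0$. For $f<e$ in $I$ we have $y_f\in P_e$, so $y_f\perp y_e$. Finally, $y_{he}=hy_e$.

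Thus $e\mapsto y_e/\|y_e\|$ extends to an equivariant isometric embedding $\ell^2(I)\to\mathcal Z$. By Theorem~\ref{thmdim},
\[
|H\backslash I|\ \leqslant\ \dim_H\mathcal Z\ =\ |H\backslash E|-\rho(\Lambda).\qedhere
\]
\end{proof}

We now return to Notation~\ref{notaxis}.

\begin{definition}[\textbf{Whitehead graphs}]
The \emph{Whitehead graph} $\Lambda_v$ of $r$ at a vertex $v$ of $T$ has vertex set $E(v)$. Its edges are the lines $M\in\Omega$ that pass through $v$. Such a line is directed from the element of $E(v)$ by which it enters $v$ to the one by which it leaves $v$.
\end{definition}

The group $G_v$ acts on $\Lambda_v$. By Lemma~\ref{lemstab} the action on the edges is free. The $G$-orbits of pairs $(v,M)$ with $v\in M\in\Omega$ correspond to the finitely many $Z$-orbits of vertices of $L$. So each $\Lambda_v$ has finitely many orbits of edges, and we may put
\[
\rho(r):=\sum_v\lceil\rho(\Lambda_v)\rceil,
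\]
where $v$ runs through representatives of the $G$-orbits of vertices that meet $L$.

Fix an order on $\Omega$ as in Proposition~\ref{propstack}. It restricts to an invariant order on the edges of every $\Lambda_v$. Call a pair $(v,M)$ $<$-essential or $>$-essential if the edge $M$ of $\Lambda_v$ has this property. Proposition~\ref{propess} gives the following.

\begin{corollary}\label{coress}
There are at least $\rho(r)$ $G$-orbits of $<$-essential pairs and at least $\rho(r)$ $G$-orbits of $>$-essential pairs.
\end{corollary}

\section{Pictures}\label{secpic}

The next proposition is the main step towards the Freiheitssatz.

\begin{proposition}\label{propcancel}
Assume $\rho(r)\geqslant2$. Let $x_1,\dots,x_k$, $k\geqslant1$, be conjugates of $r^{\pm1}$ whose product is elliptic. Then $k\geqslant2$, and there are a permutation $\sigma$ and elements $x_i'$, conjugate in $N$ to $x_{\sigma(i)}$, such that
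\[
x_1'\cdots x_k'=x_1\cdots x_k\qquad\text{and}\qquad x_1'x_2'=1.
\]
\end{proposition}

\begin{proof}
Let $\varepsilon_i\in\{\pm1\}$ be the sign for which $x_i$ is conjugate to $r^{\varepsilon_i}$. It is unique by Lemma~\ref{lemstab}.\medskip

\noindent\underline{Step 1.} \emph{The picture.}

Let $D$ be a closed disc in the plane, let $D_1,\dots,D_k$ be disjoint closed discs in its interior, and let $S$ be $D$ with the interiors of the $D_i$ removed. Orient all the circles $\partial D_i$ counterclockwise. The group $\pi_1(S)$ is free on standard loops $s_1,\dots,s_k$ around the $D_i$, whose product is $\partial D$. Let it act on $T$ through the homomorphism $\varphi\colon\pi_1(S)\to N$ with $\varphi(s_i)=x_i$.

Call a component of the preimage of $\partial D_i$ in the universal cover $\widetilde S$ a \emph{boundary line} of \emph{sign} $\varepsilon_i$. Its stabilizer is generated by a conjugate of $s_i$. This conjugate is mapped by $\varphi$ to $r_M^{\varepsilon_i}$ for a unique $M\in\Omega$, the \emph{label} of the boundary line.

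We construct an equivariant map $f\colon\widetilde S\to T$. Decompose $S$ into triangles, not necessarily embedded, with one vertex on each boundary circle. Map the vertices of $\widetilde S$ equivariantly to vertices of $T$, subject to two conditions. The vertices of a boundary line go into its label. The vertices of a component of the preimage of $\partial D$ go to a single vertex, which is possible because $x_1\cdots x_k$ is elliptic. Map the edges of $\widetilde S$ to geodesics.

The boundary of each triangle is now mapped onto a possibly degenerate tripod. The midpoint of each edge of this tripod has two preimages on that boundary. Join each such pair by a segment, keeping the segments disjoint, and extend $f$ so that it is transverse to the midpoints and the segments are their preimages.

The map $f$ sends each boundary line homeomorphically onto its label, preserving the orientation exactly if the sign is $+1$. The preimage of the set of all midpoints of edges of $T$ projects to a compact $1$-manifold in $S$ that misses $\partial D$. We ignore its closed components and call the others \emph{arcs}. The two sides of a lifted arc are mapped into the two halves of an edge of $T$.

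The endpoints of the arcs cut the circles $\partial D_i$ into \emph{corners}. A lifted corner is mapped onto the two half-edges of a line $M\in\Omega$ at some vertex $v$. Each corner thus has a \emph{type} $(v,M)$, well defined up to the action of $G$. Since boundary lines are mapped onto their labels, every $G$-orbit of such pairs occurs as a type on every circle $\partial D_i$.\medskip

\noindent\underline{Step 2.} \emph{Cancelling paths.}

Call an embedded path $\gamma$ in $S$ \emph{cancelling} if a lift of it joins two boundary lines with the same label and opposite signs. Such a path joins two different discs $D_i$ and $D_j$. The two loops that encircle them along $\gamma$ have mutually inverse images under $\varphi$.

Some homeomorphism of $S$ that fixes $\partial D$ pointwise carries the standard path between $D_1$ and $D_2$ to $\gamma$. It carries $s_1,\dots,s_k$ to elements $s'_1,\dots,s'_k$. These are conjugates of the $s_i$ in some order, they have the same product, and $\varphi(s_1's_2')=1$. So the proposition holds with $x_i'=\varphi(s_i')$ if a cancelling path exists. From now on we assume that there is none and derive a contradiction.

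A lifted arc is mapped to the midpoint of an edge $e$ of $T$. The boundary lines at its two ends pass from one side of the arc to the other in opposite directions, so their images cross $e$ in opposite directions. If they had the same label, their signs would therefore differ, and the arc would be cancelling. Hence the two labels are distinct. Direct the arc towards the end with the larger label. As the order on $\Omega$ is invariant, this does not depend on the lift.

Call a corner of $D_i$ a \emph{peak} if the arcs at both of its ends point towards $D_i$, a \emph{valley} if both point away, and a \emph{switch} otherwise. We \emph{mark} all switches, all peaks of $<$-essential type, and all valleys of $>$-essential type.\medskip

\noindent\underline{Step 3.} \emph{Every disc $D_i$ has at least two marked corners.}

The number of switches on $\partial D_i$ is even. If it is zero, then all corners of $D_i$ are peaks or all are valleys. In either case at least $\rho(r)\geqslant2$ of them are marked, by Corollary~\ref{coress} and the last sentence of Step 1.\medskip

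The discs $D_i$ and the arcs form a finite planar graph with the discs as vertices. Let $\Gamma$ be an innermost component, that is, one whose bounded complementary regions contain no other component. Each of these bounded regions is an open disc contained in $S$.\medskip

\noindent\underline{Step 4.} \emph{Every bounded region $\Delta$ of $\Gamma$ has at least two unmarked corners.}

Lift $\Delta$ together with its boundary walk to $\widetilde S$. This closed walk runs alternately along corners and along sides of arcs. Two corners joined by a side of an arc are mapped to half-edges at the same vertex of $T$. So the lifted corners have types $(v,M_1),\dots,(v,M_d)$ with one common vertex $v$, and $M_1,\dots,M_d$ is a closed path in $\Lambda_v$. For a suitable direction of the walk, this path traverses $M_j$ positively exactly if the $j$-th corner lies on a boundary line of sign $+1$. By Step 2, cyclically consecutive lines $M_j$ are distinct.

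Let $M$ be the largest of the $M_j$, and let $c$ be a corner of $\Delta$ whose lift has label $M$. Then $c$ is a peak. Suppose that $(v,M)$ is $<$-essential. Then $M$ separates its endpoints in the subgraph of $\Lambda_v$ formed by the edges that are at most $M$. Our closed path lies in this subgraph and uses $M$, so it traverses $M$ in both directions. The two corresponding corners have the same label and opposite signs. An embedded path joining them inside $\Delta$ is cancelling, contrary to our assumption. Hence $c$ is unmarked.

In the same way, the smallest of the $M_j$ gives an unmarked valley.\medskip

Let $\Gamma$ have $a$ discs, $b$ arcs and $c$ bounded regions. It has $2b$ corners, and each corner belongs to exactly one disc and exactly one region. Steps 3 and 4 give $2b\geqslant2a+2c$. But $\Gamma$ is a connected planar graph, so $a-b+c=1$ by Euler's formula. This is the desired contradiction.
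\end{proof}

\section{Freiheitssatz for groups acting on trees}

\begin{theorem}[\textbf{Freiheitssatz for groups acting on trees}]\label{thmtree}
Let $G$ act admissibly on a tree $T$, and let $r\in G$ be a hyperbolic element with $\rho(r)\geqslant2$.
\begin{itemize}
\item[(i)] Every vertex stabilizer embeds canonically into $G/\ncl{r}$.
\item[(ii)] If $r$ is not a proper power, then attaching a $2$-cell along $r$ to a $K(G,1)$-complex yields an aspherical complex.
\end{itemize}
\end{theorem}

\begin{proof}
(i) Let $g\in N=\ncl{r}$ fix a vertex. Write $g$ as a product of $k$ conjugates of $r^{\pm1}$ with $k$ minimal. If $k\geqslant1$, then Proposition~\ref{propcancel} rewrites $g$ as a product of $k-2$ such conjugates. Hence $k=0$ and $g=1$.

(ii) By Lemma~\ref{lemstab} we have $Z=\langle r\rangle\leqslant N$. A conjugate $x=gr^{\varepsilon}g^{-1}$ with $\varepsilon=\pm1$ determines $\varepsilon$ and $gZ$, so it has a well-defined \emph{symbol} $[x]:=\varepsilon\,gN\in\Z[G/N]$. The symbol is unchanged by conjugation in $N$, and $[x^{-1}]=-[x]$. Induction on $k$ with Proposition~\ref{propcancel} shows that $x_1\cdots x_k=1$ implies $[x_1]+\dots+[x_k]=0$.

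Therefore $x\mapsto[x]$ extends to a homomorphism $N\to\Z[G/N]$. The induced map on the abelianization is inverse to
\[
\theta\colon\Z[G/N]\to H_1(N),\qquad gN\mapsto grg^{-1}[N,N],
\]
so $\theta$ is an isomorphism.

Let $X$ be a $K(G,1)$-complex, and let $Y$ be obtained from it by attaching the $2$-cell. The universal cover $\widetilde Y$ arises from the cover $X_N$ of $X$ corresponding to $N$ by attaching one $2$-cell for each element of $G/N$. Thus $H_*(\widetilde Y,X_N)$ is concentrated in degree $2$, and the boundary map $H_2(\widetilde Y,X_N)\to H_1(X_N)$ is $\theta$. By (i), $N$ acts freely on $T$, so it is a free group and $H_j(X_N)=0$ for $j\geqslant2$. The long exact sequence of the pair shows that $\widetilde Y$ is acyclic. Being simply connected, it is contractible.
\end{proof}

The bound $\rho(r)\geqslant2$ is optimal.

\begin{example}
Let $A=\langle x,y\mid\ \rangle$ and $G=\langle A,t\mid txt^{-1}=y\rangle$. The action of $G$ on the Bass--Serre tree is admissible, because $\langle x\rangle$ and $\langle y\rangle$ are convex and form a malnormal family in $A$. The Whitehead graph of $r=t$ is the Bass--Serre tree of $\langle x\rangle\ast\langle y\rangle$. It has one orbit of edges and no cycles, so $\rho(r)=1$. The quotient $G/\ncl{t}$ is infinite cyclic, and $A$ does not embed into it.
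\end{example}

\section{Proof of the Main Theorem}

It remains to check the hypotheses of Theorem~\ref{thmtree} for amalgamated products.\medskip

\noindent\textbf{Proof of Theorem~\ref{thmgeneral}.}
Let $T$ be the Bass--Serre tree of $G=A\ast_UB$. At the vertices stabilized by $A$ and $B$, the sets of incident edges are $A/U$ and $B/U$. Convexity of $U$ gives (T2). An element that fixes two distinct edges also fixes two distinct edges with a common vertex. So (T1) follows from Lemma~\ref{lemmalnormal}. The element $r$ is hyperbolic, and its axis meets both orbits of vertices. To prove $\rho(r)\geqslant2$, it is by symmetry enough to show $\rho(\Lambda_v)>0$ for the vertex $v$ with stabilizer $A$.

Choose representatives $M_1,\dots,M_n$, $n\geqslant1$, for the $A$-orbits of edges of $\Lambda_v$, all starting at the vertex $U\in A/U$. Let $M_i$ end at $a_iU$. Then $a_i\notin U$, because a line does not backtrack. Put $K=\langle U,a_1,\dots,a_n\rangle$, and let $\delta$ be a non-zero cocycle on $K$ that vanishes on $U$. Then $\delta(a_i)\neq0$ for some $i$, and $\delta(gu)=\delta(g)$ for all $g\in K$ and $u\in U$. So we can define a function $F$ on the vertex set $A/U$ of $\Lambda_v$ by
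\[
F(gU)=\delta(g)(1)\ \text{ for }g\in K,\qquad F(gU)=0\ \text{ for }g\in A\setminus K.
\]
The increment of $F$ along the edge $gM_i$ is
\[
F(ga_iU)-F(gU)=
\begin{cases}
(g\delta(a_i))(1)=\delta(a_i)(g^{-1})&\text{if }g\in K,\\
0&\text{if }g\notin K.
\end{cases}
\]
These increments form a non-zero square-summable function on the edges of $\Lambda_v$. They add up to zero along every closed path, so this function lies in $\mathcal Z^\perp$. By Theorem~\ref{thmdim}, $\rho(\Lambda_v)>0$. Both claims now follow from Theorem~\ref{thmtree}.\qed\medskip

\noindent\textbf{Proof of Corollary~\ref{cormix} and Main Theorem~\ref{main}.}
The corollary follows from Theorem~\ref{thmgeneral} and Proposition~\ref{propexamples}. Taking type (a) on both sides gives the embeddings of the Main Theorem. In this case $A$, $B$ and $U$ are fundamental groups of graphs, and the associated double mapping cylinder is a two-dimensional $K(G,1)$-complex. If $r$ is not a proper power, attaching one $2$-cell gives a two-dimensional classifying space for $G/\ncl{r}$. A group with a finite-dimensional classifying space is torsion-free.\qed

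\end{document}
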